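\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Ss}{\mathcal S}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The cup product lemma and line arrangements]
{The cup product lemma, rank one local systems, and Milnor fibers of line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cup product lemma for multivalued holomorphic $1$-forms is used to bound the twisted first cohomology of the complement of a complex line arrangement independently of the number of lines. If the lines about which a rank one local system has nontrivial monodromy are not concurrent, then its first cohomology has dimension at most~$186$. The bound drops to~$7$ if the monodromy is nontrivial about every line. As an application, the Milnor fiber of an arrangement of $d$ lines which are not concurrent has first Betti number at most $d+15$.
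\end{abstract}

\maketitle

\section*{Introduction}

Let $\A$ be a finite set of lines in $\PP^2=\PP^2(\C)$ and let $U$ be the complement of their union. A rank one local system $L_t$ on $U$ is determined by its monodromies $t=(t_\ell)_{\ell\in\A}$ about the lines, where $t_\ell\in\C^*$ and $\prod t_\ell=1$. We will call $t$ a \textit{character} and $\{\ell\mid t_\ell\neq1\}$ its \textit{support}. By a theorem of Arapura~\cite{Ar}, as completed in \cite{ACM} and \cite{BW}, each of the \textit{characteristic varieties}
\[
\mathcal V_j(\A)=\{\,t\mid\dim H^1(U,L_t)\geq j\,\}
\]
is a finite union of torsion translates of subtori. The simplest components are the \textit{local} ones. If exactly $\mu\geq3$ lines of $\A$ pass through a point~$p$, and $T_p$ is the torus of characters supported on these lines, then $\dim H^1(U,L_t)=\mu-2$ for each $t\in T_p\sm\{1\}$. So the cohomology can be arbitrarily large. The problem considered in this paper is whether it can be large for any other reason.

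For the general point of a positive-dimensional component through~$1$, the answer is known. Such components come from pencils of curves whose special members are unions of lines (see \cite{LY}, \cite{FY}). By the work of Pereira and Yuzvinsky~\cite{PY}, Stipins, and Yuzvinsky~\cite{Yu}, a pencil of degree greater than~$1$ with irreducible general member has at most four such members. Hence $\dim H^1(U,L_t)\leq2$ at the general point of such a component, unless it is local. This says nothing about special points, translated components~\cite{Su}, or isolated points, and the characters which compute the cohomology of the Milnor fiber may be of these kinds. For such characters, the general bounds known to the author, such as those of \cite{Li} and \cite{CDO}, grow linearly with the number of lines. In this paper, a bound is obtained which does not depend on the arrangement.

\begin{thm}\label{main thm}
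Let $\A$ be a line arrangement in $\PP^2$ and let $t\neq1$ be a character whose support does not consist of concurrent lines.
\begin{enumerate}
\item[(a)] If $t_\ell\neq1$ for every $\ell\in\A$, then $\dim H^1(U,L_t)\leq7$.
\item[(b)] In all cases, $\dim H^1(U,L_t)\leq186$.
\end{enumerate}
\end{thm}

A long-standing question asks to what extent the characteristic varieties are determined by the combinatorics of~$\A$. The theorem answers it from a fixed depth on.

\begin{cor}\label{depth cor}
For every line arrangement $\A$ and every $j\geq187$, the set $\mathcal V_j(\A)\sm\{1\}$ is the union of the sets $T_p\sm\{1\}$, where $p$ ranges over the points which lie on at least $j+2$ lines of~$\A$.
\end{cor}

The proof takes its use of nonnegative forms from the approach of Napier and Ramachandran to Gromov's cup product lemma (see Sections~2 and~5 of~\cite{NR}). They replace a holomorphic $1$-form $\omega$ with the closed nonnegative form $\sqrt{-1}\,\omega\wedge\bar\omega$, multiply by the Levi form of a plurisubharmonic function, and apply Stokes' theorem. The first step is well suited to a unitary local system, because $\sqrt{-1}\,\omega\wedge\bar\omega$ is single-valued even though $\omega$ is not. Under the hypotheses of~\cite{NR}, the boundary term vanishes. Here the analogous term is an intersection number, and splits into a sum of Hermitian forms in~$\omega$, one for each multiple point, with rank bounded in terms of the multiplicity. The equation $\omega\wedge\omega=0$ becomes a quadratic identity among these Hermitian forms (Lemma~\ref{cup lemma}). If the space of $1$-forms is large, this identity forces too many pairs of lines to meet at points of high multiplicity, contradicting an inequality of Langer~\cite{La}.

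Suppose now that $\A$ consists of $d$ lines, let $f$ be the product of their linear equations, and let $F=f^{-1}(1)\subset\C^3$ be the Milnor fiber. The characteristic polynomial of the monodromy on $H^1(F,\C)$, which is the Alexander polynomial of~$\A$, has the form
\[
(x-1)^{d-1}\prod_{k\geq2}\Phi_k(x)^{e_k},
\]
where $\Phi_k$ is the $k$th cyclotomic polynomial. Papadima and Suciu~\cite{PS} proved that $e_3\leq2$ if no point has multiplicity $6,9,12,\dots$, and they conjectured that $e_k=0$ for prime powers $k>4$ if the lines are not concurrent. For the related problem of bounding Alexander polynomials of irreducible curves, see~\cite{CL}. The following shows that, apart from the power of $x-1$, only finitely many polynomials occur.

\begin{thm}\label{Milnor thm}
Let $\A$ be an arrangement of $d$ lines in $\PP^2$ which are not concurrent. Then
\[
e_2\leq2,\qquad e_3\leq4,\qquad e_4\leq7,\qquad e_5\leq3,
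\]
$e_k=0$ for $k\geq6$, and $e_ke_{k'}=0$ whenever $k$ and $k'$ are relatively prime. In particular,
\[
b_1(F)\leq d+15.
\]
\end{thm}

\begin{rmks}
1. The constants are probably not optimal. The Hesse arrangement has $e_2=e_4=2$ and $b_1(F)=d+5$, and the author knows no example with larger values. The case $k=5$ of the conjecture of Papadima and Suciu is not decided here.

\noindent 2. The vanishing of $e_k$ for $k\geq6$ requires only one $1$-form at a time. To the author's recollection, it has been announced recently by B.~Xie and C.~Yu, who combine a vanishing criterion with an inequality of Hirzebruch type. The author has not been able to check this reference, and claims no novelty for that assertion. The contribution of this paper is the bounds on the dimensions.

\noindent 3. By passing to a general plane section, one gets the corresponding statements for hyperplane arrangements in any dimension.
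\end{rmks}

The cup product lemma is proved in Section~\ref{cup sect}. Part~(a) of Theorem~\ref{main thm} is deduced from it in Section~\ref{full sect}, and Theorem~\ref{Milnor thm} in Section~\ref{Milnor sect}. Lines with trivial monodromy contribute additional classes. These are bounded in Section~\ref{general sect}, which contains the proofs of part~(b) and of Corollary~\ref{depth cor}.

\section{A cup product lemma for line arrangements}\label{cup sect}

We fix a character $t\neq1$ of finite order~$k$. Its support will be denoted by~$\Ss$ and the number of lines in $\Ss$ by~$d$. For $\ell\in\Ss$, we write
\[
t_\ell=\exp(-2\pi\sqrt{-1}\,\alpha_\ell),\qquad0<\alpha_\ell<1.
\]
For a point $p$, we let $\mu_p$ be the number of lines of $\Ss$ through~$p$, and we let $\alpha_p$ be the sum of the numbers $\alpha_\ell$ over these lines. By a \textit{multiple point} we will mean a point with $\mu_p\geq2$, and sums over $p$ will be taken over the multiple points. Counting pairs of lines gives
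\begin{equation}\label{pairs eq}
\sum_p\mu_p(\mu_p-1)=d(d-1).
\end{equation}

We first recall the usual passage to a cyclic covering (cf.~\cite{Es}). Let $Z$ be the blowup of $\PP^2$ at all of the multiple points, let $E_p$ be the exceptional curve over~$p$, let $H$ be the pullback of the class of a line, and let $\tilde\ell$ denote the strict transform of a line~$\ell$. The curves $E_p$ and $\tilde\ell$, $\ell\in\Ss$, form a divisor with normal crossings. On its complement, $t$ defines a connected covering whose deck group is the group $G\subset\C^*$ of $k$th roots of unity. Let $Y_0\to Z$ be the normal branched covering which extends it. The singularities of $Y_0$ are cyclic quotient singularities, and they lie over the crossings (see Section~III.5 of~\cite{BPV}). Let $Y\to Y_0$ be the minimal resolution and let $\pi\colon Y\to Z$ be the induced map. The group $G$ acts on the smooth projective surface~$Y$. The curves contracted by $\pi$ are rational, and their intersection matrix is negative definite.

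We set
\[
V(t)=\{\,\omega\in H^0(Y,\Omega^1_Y)\mid g^*\omega=g\cdot\omega\text{ for all }g\in G\,\}.
\]
The action is normalized so that an element of $V(t)$, viewed as a multivalued form on~$U$, is multiplied by $t_\ell$ upon continuation around~$\ell$. Replacing $t$ with $t^{-1}$ leaves $Y$ unchanged and replaces each $\alpha_\ell$ with $1-\alpha_\ell$.

Let $\Delta=Y\sm\pi^{-1}(U)$. Let $K$ be the space of divisors $\Xi$ with complex coefficients which are supported in~$\Delta$, are homologous to~$0$ in~$Y$, and satisfy $g^*\Xi=g\cdot\Xi$ for all $g\in G$.

\begin{lem}\label{decomposition lemma}
We have
\[
\dim H^1(U,L_t)=\dim V(t)+\dim V(t^{-1})+\dim K.
\]
A curve which dominates some $E_p$, or some $\tilde\ell$ with $\ell\in\Ss$, has coefficient~$0$ in every element of~$K$. If $\Ss=\A$, then $K=0$.
\end{lem}
\begin{proof}
The cohomology sequence of the pair $(Y,Y\sm\Delta)$ and duality give a $G$-equivariant exact sequence
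\[
0\to H^1(Y,\C)\to H^1(Y\sm\Delta,\C)\to H_2(\Delta,\C)\to H^2(Y,\C).
\]
The irreducible components of $\Delta$ form a basis for $H_2(\Delta,\C)$. The groups $H^1(U,L_t)$ and $H^1(U,L_{t^{-1}})$ are the two conjugate eigenspaces of $H^1(Y\sm\Delta,\C)$ for the characters $g\mapsto g^{\pm1}$. The formula now follows from the Hodge decomposition of $H^1(Y,\C)$.

A component of $\Delta$ with nontrivial stabilizer in $G$ has coefficient~$0$ in every element of~$K$. For $\ell\in\Ss$, a curve dominating $\tilde\ell$ is fixed pointwise by $t_\ell\neq1$. If $\alpha_p\notin\Z$, then a curve dominating $E_p$ is likewise fixed pointwise by a nontrivial element. If $\alpha_p\in\Z$, then the covering is unramified along~$E_p$. Its restriction to $E_p$ has monodromy $t_\ell$ about the point $E_p\cap\tilde\ell$, so the stabilizer is again nontrivial. Thus, if $\Ss=\A$, an element of $K$ is supported on the curves contracted by~$\pi$, and it vanishes by negative definiteness.
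\end{proof}

For $\omega\in V(t)$, the form
\[
\beta_\omega=\sqrt{-1}\,\omega\wedge\bar\omega
\]
is closed, nonnegative, and $G$-invariant. Let $\eta$ be the pullback to $Y$ of the Fubini--Study form for which a line has area~$1$, and set
\[
h(\omega)=\frac1k\int_Y\beta_\omega\wedge\eta\qquad\text{and}\qquad m_p(\omega)=\frac1k\int_{\pi^*E_p}\beta_\omega.
\]
Then $h$ is a positive definite Hermitian form on $V(t)$, and each $m_p$ is a nonnegative Hermitian form.

\begin{lem}[Cup product lemma]\label{cup lemma}
The forms $h$ and $m_p$ have the following properties:
\begin{enumerate}
\item[(a)] For each $\ell\in\Ss$, we have $\sum_{p\in\ell}m_p=h$.
\item[(b)] For all $\omega_1,\omega_2\in V(t)$, we have
\[
\frac1k\int_Y\beta_{\omega_1}\wedge\beta_{\omega_2}=h(\omega_1)h(\omega_2)-\sum_pm_p(\omega_1)m_p(\omega_2).
\]
In particular, $\sum_pm_p(\omega)^2=h(\omega)^2$ for every $\omega\in V(t)$.
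\item[(c)] If $\alpha_p\notin\Z$, then $m_p=0$. If $\alpha_p\in\Z$, then $m_p$ has rank at most $\alpha_p-1$. In either case, the rank is at most $\mu_p-2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\omega\in V(t)$. The pullback of $\omega$ to a rational curve vanishes. So does its pullback to a curve which is fixed pointwise by some $g\neq1$, since $g^*\omega=g\cdot\omega$. Hence $\beta_\omega$ has integral~$0$ over each curve contracted by~$\pi$, over $\pi^*\tilde\ell$ for each $\ell\in\Ss$, and over $\pi^*E_p$ whenever $\alpha_p\notin\Z$.

For~(a), let $\ell(z)$ be a linear equation for~$\ell$ and consider the plurisubharmonic function $\varphi=\log(|z|^2/|\ell(z)|^2)$ on $\PP^2\sm\ell$. On~$Y$, the Poincar\'e--Lelong formula reads
\[
\frac{\sqrt{-1}}{2\pi}\,\partial\bar\partial\varphi=\eta-\Bigl[\pi^*\tilde\ell+\sum_{p\in\ell}\pi^*E_p\Bigr].
\]
We multiply by the closed form $\beta_\omega$ and integrate. The left-hand side contributes~$0$ by Stokes' theorem, and (a) follows.

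For~(b), note that $Y_0$ has only quotient singularities. So $H^2(Y,\R)$ is the orthogonal direct sum of $H^2(Y_0,\R)$ and the span of the contracted curves. The class of $\beta_\omega$ is orthogonal to these curves and is $G$-invariant. It therefore lies in $H^2(Y_0,\R)^G=\pi^*H^2(Z,\R)$. Pairing with $\pi^*H$ and with the classes $\pi^*E_p$, we find that
\[
[\beta_\omega]=\pi^*\Bigl(h(\omega)H-\sum_pm_p(\omega)E_p\Bigr).
\]
This gives the first formula in~(b). The second follows because $\beta_\omega\wedge\beta_\omega\equiv0$.

It remains to prove~(c) when $\alpha_p\in\Z$. The kernel of $m_p$ consists of the forms whose pullbacks to the curves dominating $E_p$ vanish. Choose an affine coordinate $s$ on $E_p$ for which the points $s_\ell=E_p\cap\tilde\ell$, $p\in\ell\in\Ss$, are finite. Viewed as a multivalued form on~$E_p$, the pullback of $\omega$ is
\[
P(s)\prod_{\ell}(s-s_\ell)^{-\alpha_\ell}\,ds,
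\]
where $P$ is single-valued and holomorphic away from the points~$s_\ell$. This form is square integrable. Integrability at the points $s_\ell$ shows that $P$ is entire, and integrability at infinity then shows that $P$ is a polynomial of degree at most $\alpha_p-2$. Hence the rank of $m_p$ is at most $\alpha_p-1$. Finally, $\alpha_p\leq\mu_p-1$ because each $\alpha_\ell$ is less than~$1$.
\end{proof}

\begin{rmks}
1. If $h(\omega_1)=h(\omega_2)=1$, then the right-hand side in~(b) is equal to $\frac12\sum_p(m_p(\omega_1)-m_p(\omega_2))^2$. Thus $\omega_1\wedge\omega_2\equiv0$ exactly when the two forms have the same boundary terms.

\noindent 2. For a form pulled back from the base of a pencil, (a) and (b) reduce to B\'ezout's theorem at the base points, as in the theory of multinets~\cite{FY}. What matters below is that they hold for every form, whether or not there is a pencil.
\end{rmks}

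\section{Proof of the bound for characters of full support}\label{full sect}

We keep the notation of Section~\ref{cup sect}. The cup product lemma will be used mainly through the following inequality:

\begin{prop}\label{rank prop}
Let $W\subset V(t)$ be a subspace of dimension $q\geq1$ and let $r_p$ be the rank of the restriction of $m_p$ to~$W$. Then
\[
\frac q{q+1}\,d^2\leq\sum_p\frac{r_p}{r_p+1}\,\mu_p^2.
\]
\end{prop}
\begin{proof}
Let $M_p$ be the nonnegative operator on $W$ which represents $m_p$ with respect to~$h$. The mean of $m_p(\omega)^2$ over the unit sphere in $(W,h)$ is
\[
\frac{(\tr M_p)^2+\tr(M_p^2)}{q(q+1)}.
\]
Indeed, in an orthonormal basis of eigenvectors, the mean of $|x_i|^2|x_j|^2$ is $(1+\delta_{ij})/(q(q+1))$. Since $r_p\tr(M_p^2)\geq(\tr M_p)^2$, part~(b) of Lemma~\ref{cup lemma} gives
\[
q(q+1)=\sum_p\bigl[(\tr M_p)^2+\tr(M_p^2)\bigr]\geq\sum_{r_p>0}\frac{r_p+1}{r_p}(\tr M_p)^2.
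\]
On the other hand, taking traces in part~(a) and summing over the lines of~$\Ss$, we get $\sum_p\mu_p\tr M_p=dq$. The Schwarz inequality now yields
\[
d^2q^2\leq q(q+1)\sum_p\frac{r_p}{r_p+1}\,\mu_p^2.\qedhere
\]
\end{proof}

An estimate in the opposite direction is provided by the following sharpening of Hirzebruch's inequality:

\begin{thm}[Langer, Proposition~11.3.1 of~\cite{La}]\label{Langer thm}
If no point lies on more than $2d/3$ of the lines of an arrangement of $d$ lines in~$\PP^2$, then $\sum_p\mu_p\geq d^2/3+d$, where the sum is over the multiple points.
\end{thm}

The existence of a single nonzero form guarantees that the hypothesis is satisfied.

\begin{lem}\label{Langer lemma}
Assume that the lines of $\Ss$ are not concurrent and that $V(t)\neq0$. Then $\mu_p<2d/3$ for every multiple point~$p$, and
\begin{equation}\label{Langer eq}
\sum_p\mu_p(\mu_p-2)<\frac23\,d^2.
\end{equation}
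\end{lem}
\begin{proof}
Fix $\omega\in V(t)$ with $h(\omega)=1$ and write $m_p$ for $m_p(\omega)$. Let $o$ be a multiple point and let $n=d-\mu_o\geq1$. For $p\neq o$, let $n_p$ be the number of lines of $\Ss$ which contain $p$ but not~$o$. If $m_p>0$, then $\mu_p\geq3$ by part~(c) of Lemma~\ref{cup lemma}, and hence $n_p\geq2$. Parts~(a) and~(b) give
\[
\sum_{p\neq o}n_pm_p=n\qquad\text{and}\qquad\sum_{p\neq o}m_p^2=1-m_o^2.
\]
Moreover,
\[
\sum_{p\neq o,\ m_p>0}n_p^2\leq2\sum_{p\neq o}n_p(n_p-1)=2n(n-1)<2n^2.
\]
The Schwarz inequality therefore gives $1-m_o^2>1/2$, so $1-m_o>1/4$. Summing (a) over the lines through~$o$, we get
\[
\frac{\mu_o}4<\mu_o(1-m_o)\leq\sum_{p\neq o}m_p\leq\frac n2.
\]
Thus $\mu_o<2n$; that is, $\mu_o<2d/3$. By \eqref{pairs eq} and Theorem~\ref{Langer thm}, the sum in \eqref{Langer eq} is at most $2d^2/3-2d$.
\end{proof}

It will be convenient to combine these facts as follows:

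\begin{cor}\label{linear cor}
Assume that the lines of $\Ss$ are not concurrent, and let $W$, $q$, and $r_p$ be as in Proposition~\ref{rank prop}. Suppose that $A\geq0$ and $B>0$ are constants such that
\[
\frac{r_p}{r_p+1}\,\mu_p\leq A(\mu_p-1)+B(\mu_p-2)
\]
whenever $r_p>0$. Then $q/(q+1)<A+\frac23B$.
\end{cor}
\begin{proof}
The assumed inequality also holds when $r_p=0$. Multiply it by~$\mu_p$, sum over~$p$, and apply Proposition~\ref{rank prop}, \eqref{pairs eq}, and~\eqref{Langer eq}.
\end{proof}

\begin{thm}\label{pure thm}
If the lines of $\Ss$ are not concurrent, then
\[
\dim V(t)+\dim V(t^{-1})\leq7.
\]
\end{thm}
\begin{proof}
Let $q$ and $q'$ be the two dimensions, and let $r_p$ and $r_p'$ be the ranks of the corresponding Hermitian forms at~$p$. For $\mu\geq2$, we have
\[
\frac49(\mu-1)+\frac23(\mu-2)-\frac{\mu-2}{\mu-1}\,\mu=\frac{(\mu-4)^2}{9(\mu-1)}\geq0.
\]
Since $r_p\leq\mu_p-2$, Corollary~\ref{linear cor} applies with $A=4/9$ and $B=2/3$ if $q\geq1$. We get $q/(q+1)<8/9$, so $q\leq7$. In the same way, $q'\leq7$. This proves the claim if $qq'=0$.

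Suppose that $q\geq q'\geq1$. Part~(c) of Lemma~\ref{cup lemma}, applied to $t$ and to~$t^{-1}$, gives $r_p+r_p'\leq\mu_p-2$. Therefore
\[
\frac{r_p}{r_p+1}+\frac{r_p'}{r_p'+1}\leq2-\frac4{r_p+r_p'+2}\leq2-\frac4{\mu_p}.
\]
By Proposition~\ref{rank prop} and \eqref{Langer eq},
\[
\frac q{q+1}+\frac{q'}{q'+1}\leq\frac2{d^2}\sum_p\mu_p(\mu_p-2)<\frac43.
\]
This forces $q'=1$ and $q\leq4$.
\end{proof}

\begin{proof}[Proof of part~(a) of Theorem~\ref{main thm}]
For characters of finite order, the claim follows from Lemma~\ref{decomposition lemma} and Theorem~\ref{pure thm}. Since $\mathcal V_8(\A)$ is a finite union of torsion translates of subtori, the characters of finite order are Zariski dense in it. The condition that $t_\ell\neq1$ for all $\ell$ is Zariski open, so no point of $\mathcal V_8(\A)$ satisfies it.
\end{proof}

\section{An application to Milnor fibers}\label{Milnor sect}

The Milnor fiber $F$ is a cyclic covering of $U$ of degree~$d$. Accordingly, $H^1(F,\C)$ is the direct sum of the groups $H^1(U,L_t)$ for the constant characters $t=(\lambda,\dots,\lambda)$ with $\lambda^d=1$, and these summands are the eigenspaces of the monodromy (see~\cite{CS}). For $0<\alpha<1$ with $d\alpha\in\Z$, let $q(\alpha)=\dim V(t)$, where $t$ is the character with $\alpha_\ell=\alpha$ for all~$\ell$. If $\alpha$ has denominator $k$ in lowest terms, then Lemma~\ref{decomposition lemma} gives
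\begin{equation}\label{ek eq}
e_k=q(\alpha)+q(1-\alpha).
\end{equation}
Here $\Ss=\A$ and $\alpha_p=\alpha\mu_p$. So, by part~(c) of Lemma~\ref{cup lemma}, whenever $r_p>0$ we have
\begin{equation}\label{Milnor rank eq}
k\mid\mu_p,\qquad\alpha\mu_p\geq2,\qquad\text{and}\qquad\frac{r_p}{r_p+1}\,\mu_p\leq\mu_p-\frac1\alpha.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Milnor thm}]
Suppose that $q(\alpha)>0$. Proposition~\ref{rank prop}, applied to a subspace of dimension~$1$, gives
\begin{equation}\label{one form eq}
d^2\leq\sum_{k\mid\mu_p,\ \alpha\mu_p\geq2}\mu_p^2.
\end{equation}
For $\mu\geq6$, we have $\mu^2\leq\frac32\mu(\mu-2)$. So \eqref{Langer eq} shows that some point which occurs in this sum has $\mu_p\leq5$. Hence $e_k=0$ for $k\geq6$, and $q(\alpha)=0$ for $\alpha\leq1/3$.

Next, suppose that $e_k$ and $e_{k'}$ are both positive, where $k$ and $k'$ are relatively prime. We add two corresponding instances of~\eqref{one form eq}. A double point occurs in neither sum, and a point with $3\leq\mu_p\leq5$ occurs in at most one. Thus each point contributes at most $3\mu_p(\mu_p-2)$ in total. We get $2d^2\leq3\sum\mu_p(\mu_p-2)$, which contradicts~\eqref{Langer eq}.

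To bound the multiplicities, we apply Corollary~\ref{linear cor} with $W=V(t)$, using~\eqref{Milnor rank eq}.
\begin{enumerate}
\item[(i)] If $\alpha\leq1/2$, then we may take $A=0$ and $B=1$. We get $q/(q+1)<2/3$, so $q(\alpha)\leq1$.
\item[(ii)] If $\alpha=2/3$, then we may take $A=B=1/2$. We get $q/(q+1)<5/6$, so $q(2/3)\leq4$.
\item[(iii)] If $\alpha=3/5$, then we may take $A=1/12$ and $B=1$, because $\mu-\frac53\leq\frac1{12}(\mu-1)+(\mu-2)$ for $\mu\geq5$. We get $q/(q+1)<3/4$, so $q(3/5)\leq2$.
\end{enumerate}
If $k\nmid d$, then $e_k=0$. Otherwise, \eqref{ek eq} gives
\[
e_2=2q(1/2)\leq2,\qquad e_3=q(2/3)\leq4,\qquad e_5=q(2/5)+q(3/5)\leq3,
\]
while $e_4\leq7$ by Theorem~\ref{pure thm}. Finally,
\[
b_1(F)=d-1+(e_2+2e_4)+2e_3+4e_5.
\]
At most one of the last three terms is nonzero, and each is at most~$16$.
\end{proof}

\begin{rmk}
Proposition~\ref{rank prop} is sharp. For the dual Hesse arrangement, which has $9$ lines and $12$ triple points, we have $q(2/3)=2$ and both sides are equal to~$54$. For the Hesse arrangement, which has $12$ lines and $9$ quadruple points, we have $q(3/4)=2$ and both sides are equal to~$96$.
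\end{rmk}

\section{The bound for arbitrary characters}\label{general sect}

We return to the setting of Section~\ref{cup sect} and assume that the lines of $\Ss$ are not concurrent. Recall that $d$, $\mu_p$, and the multiple points refer to the support $\Ss$ and not to~$\A$. It remains to bound $\dim K$.

Following Artal Bartolo~\cite{Art}, who described this part of the cohomology by means of a twisted intersection matrix, we will call a line $\ell\in\A\sm\Ss$ \textit{inner} if $\alpha_p\in\Z$ at every point $p$ at which $\ell$ meets a line of~$\Ss$. Each such point is then a multiple point. Let $\B$ be the set of inner lines. For $\ell\in\B$, let $\nu_\ell$ be the number of multiple points on~$\ell$. Then
\begin{equation}\label{inner eq}
\sum_{p\in\ell}\mu_p=d\qquad\text{and}\qquad2\leq\nu_\ell\leq d/2.
\end{equation}
We set
\[
w_\ell=\frac1{\nu_\ell-1},\qquad\sigma=\sum_{\ell\in\B}w_\ell,\qquad\text{and}\qquad R=\sum_p\mu_p^2.
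\]
By \eqref{pairs eq}, we have $R\leq2d(d-1)<2d^2$.

\begin{lem}\label{K lemma}
If $\B$ is empty, then $K=0$. Otherwise, $\dim K<\frac12\sigma^2+\sigma$.
\end{lem}
\begin{proof}
Let $\Xi\in K$. If $\ell\in\A\sm\Ss$ is not inner, then the covering has nontrivial monodromy along~$\ell$. Each curve dominating $\tilde\ell$ then has nontrivial stabilizer, and so does not occur in~$\Xi$. By Lemma~\ref{decomposition lemma}, $\Xi$ is therefore a combination of curves over inner lines and curves contracted by~$\pi$.

If $\ell$ is inner, then $\tilde\ell$ does not meet the branch locus. Hence $\pi^{-1}(\tilde\ell)$ consists of $k$ disjoint copies of~$\tilde\ell$. These have self-intersection $1-\nu_\ell$, meet no contracted curve, and are permuted simply transitively by~$G$. Fix one copy $C_\ell$ and let $c_\ell$ be its coefficient in~$\Xi$. The coefficients of the other copies are obtained from $c_\ell$ by multiplication by roots of unity. If all of the $c_\ell$ vanish, then $\Xi$ is supported on the contracted curves, so $\Xi=0$. Thus $\Xi\mapsto(c_\ell/\sqrt{w_\ell})$ embeds $K$ in~$\C^\B$.

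For distinct $\ell,\ell'\in\B$, write $\ell\sim\ell'$ if their point of intersection is not a multiple point. In this case, $C_\ell$ meets exactly one copy of~$\tilde\ell'$, transversely and in one point. Otherwise, it meets none. The equation $\Xi\cdot C_\ell=0$ therefore reads
\[
(\nu_\ell-1)c_\ell=\sum_{\ell'\sim\ell}u_{\ell\ell'}c_{\ell'},
\]
where the $u_{\ell\ell'}$ are roots of unity which do not depend on~$\Xi$. So the image of $K$ is fixed pointwise by the matrix with entries $u_{\ell\ell'}\sqrt{w_\ell w_{\ell'}}$ for $\ell\sim\ell'$ and $0$ elsewhere. It follows that $\dim K$ is at most the square of the Hilbert--Schmidt norm of this matrix. Setting $s_p=\sum_{p\in\ell\in\B}w_\ell$ and summing over ordered pairs, we get
\[
\dim K\leq\sum_{\ell\sim\ell'}w_\ell w_{\ell'}
=\sigma^2-\sum_ps_p^2+\sum_{\ell\in\B}(\nu_\ell-1)w_\ell^2
=\sigma^2+\sigma-\sum_ps_p^2.
\]
By \eqref{inner eq}, we have $\sum\mu_ps_p=d\sigma$. Hence $\sum s_p^2\geq d^2\sigma^2/R>\sigma^2/2$.
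\end{proof}

We will show that $\sigma\leq18$. In what follows, lines are also regarded as points of the dual plane.

\begin{lem}\label{conic lemma}
If $\B'\subset\B$ lies on a conic in the dual plane, then $\sum_{\ell\in\B'}w_\ell\leq6$.
\end{lem}
\begin{proof}
For $\ell\in\B$, the Schwarz inequality and \eqref{inner eq} give
\[
\sum_{p\in\ell}\mu_p(\mu_p-1)\geq\frac{d(d-\nu_\ell)}{\nu_\ell}\geq\frac{d(d-1)}{2\nu_\ell-1}\geq\frac{d(d-1)}3\,w_\ell.
\]
The second inequality uses $d\geq2\nu_\ell$ and the third uses $\nu_\ell\geq2$. So, by \eqref{pairs eq}, if each multiple point lies on at most $j$ members of a subset of~$\B$, then the sum of the $w_\ell$ over this subset is at most~$3j$. For a smooth conic, we may take $j=2$.

A singular conic is a union of at most two pencils. It therefore suffices to show that the sum over the inner lines through a point $o$ is at most~$3$. If $o$ is not a multiple point, then we may take $j=1$. If $o$ is a multiple point, let $n=d-\mu_o\geq1$. For an inner line $\ell$ through~$o$, the other $\nu_\ell-1$ multiple points on $\ell$ lie only on lines of $\Ss$ which miss~$o$, and their multiplicities add up to~$n$. Hence
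\[
\sum_{p\in\ell,\ p\neq o}\mu_p(\mu_p-1)\geq\frac12\sum_{p\in\ell,\ p\neq o}\mu_p^2\geq\frac{n^2}2\,w_\ell.
\]
The sum of the left-hand sides over all such lines is at most $n(n-1)$, so the sum of the $w_\ell$ is at most~$2$.
\end{proof}

We will need the following standard fact. It combines the criterion for stability of weighted points in projective space (Chapter~3 of~\cite{MFK}) with the theorem of Kempf and Ness~\cite{KN}.

\begin{prop}\label{balanced prop}
Let $v_i$ be finitely many nonzero vectors in~$\C^N$, with positive rational weights $a_i$ whose sum is~$a$. Assume that, for $0<j<N$, the vectors in any subspace of dimension~$j$ have total weight less than $ja/N$. Then there is a Hermitian inner product on $\C^N$ for which the orthogonal projections $P_i$ onto the lines $\C v_i$ satisfy $\sum a_iP_i=(a/N)\,\mathrm{Id}$.
\end{prop}

The use of such a normalization to count incidences is borrowed from the work of Dvir, Saraf, and Wigderson~\cite{DSW} and of de~Borbon and Panov~\cite{dBP}. Here it is applied to the squares of the linear forms.

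\begin{lem}\label{sigma lemma}
We have $\sigma\leq18$.
\end{lem}
\begin{proof}
Suppose that $\sigma>18$. Then $\B\neq\emptyset$, so $d\geq4$ by~\eqref{inner eq}. For each $\ell\in\Ss\cup\B$, let $v_\ell$ be the square of a linear equation for~$\ell$. This is a vector in the $6$-dimensional space of quadratic forms. We give it the weight
\[
a_\ell=1\quad\text{if }\ell\in\Ss,\qquad\qquad a_\ell=\frac{3dw_\ell}\sigma\quad\text{if }\ell\in\B.
\]
The total weight is~$4d$, and each weight is at most~$d/4$.

We check that a subspace of dimension~$j$, $0<j<6$, carries weight less than $2dj/3$. Any three of the vectors are linearly independent, so the weight is at most $dj/4$ if $j\leq2$. If $3\leq j\leq5$, then the subspace lies in a hyperplane, so the corresponding lines lie on a conic in the dual plane. By Lemma~\ref{conic lemma}, the weight is then at most $d+18d/\sigma<2d\leq2dj/3$.

Proposition~\ref{balanced prop} now provides projections $P_\ell$ with
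\[
\sum_{\ell,\ell'}a_\ell a_{\ell'}\tr(P_\ell P_{\ell'})=\frac{(4d)^2}6=\frac83\,d^2,
\]
where $\ell$ and $\ell'$ range over $\Ss\cup\B$. For a multiple point~$p$, let $a_p=\sum_{\ell\ni p}a_\ell$. The vectors $v_\ell$ with $p\in\ell$ lie in a subspace of dimension~$3$. So the nonnegative operator $\sum_{\ell\ni p}a_\ell P_\ell$ has rank at most~$3$ and trace~$a_p$, and hence
\[
\sum_{\ell,\ell'\ni p}a_\ell a_{\ell'}\tr(P_\ell P_{\ell'})\geq\frac13\,a_p^2.
\]
All of the terms are nonnegative, and two distinct lines have only one point in common. Comparing the terms with $\ell\neq\ell'$, we get
\begin{equation}\label{frame eq}
\frac13\sum_pa_p^2-\Bigl(\sum_p\sum_{\ell\ni p}a_\ell^2-\sum_\ell a_\ell^2\Bigr)\leq\frac83\,d^2.
\end{equation}
By \eqref{pairs eq}, the expression in parentheses is equal to
\[
\sum_p\mu_p-d+\sum_{\ell\in\B}(\nu_\ell-1)a_\ell^2=R-d^2+\frac{9d^2}\sigma.
\]
By \eqref{inner eq}, we have $\sum\mu_pa_p=R+3d^2$, and therefore $\sum a_p^2\geq(R+3d^2)^2/R$. With $x=R/d^2$, the inequality \eqref{frame eq} thus implies that
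\[
\frac9\sigma\geq\frac{(x+3)^2}{3x}-(x-1)-\frac83=\frac13-\frac{2x}3+\frac3x.
\]
The right-hand side is decreasing in~$x$ and is equal to $1/2$ at $x=2$. Since $0<x<2$, we get $\sigma<18$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of part~(b) of Theorem~\ref{main thm}]
If $t$ has finite order, then Lemmas~\ref{K lemma} and~\ref{sigma lemma} give $\dim K<180$. So, by Lemma~\ref{decomposition lemma} and Theorem~\ref{pure thm},
\[
\dim H^1(U,L_t)\leq7+179=186.
\]
The characters whose support contains three nonconcurrent lines form a Zariski open set. We have shown that this set contains no point of finite order of $\mathcal V_{187}(\A)$. Since such points are Zariski dense in $\mathcal V_{187}(\A)$, the two sets are disjoint.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{depth cor}]
By Theorem~\ref{main thm}, the support of any $t\in\mathcal V_j(\A)\sm\{1\}$ consists of lines through a single point. So it suffices to verify the formula $\dim H^1(U,L_t)=\mu-2$ for $t\in T_p\sm\{1\}$, where $\mu\geq2$ is the number of lines of $\A$ through~$p$.

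The complement $U'$ of these $\mu$ lines is a bundle with fiber $\C$ over a sphere with $\mu$ punctures, and $L_t$ extends to a nontrivial local system on~$U'$. Hence $\dim H^1(U',L_t)=\mu-2$. For each of the remaining lines $\ell\in\A$, let $\ell^\circ$ be the set of points of $\ell$ which lie on no other line of~$\A$. Removing finitely many points from $U'$ does not change its first cohomology, so we have the exact Gysin sequence
\[
0\to H^1(U',L_t)\to H^1(U,L_t)\to\bigoplus_{\ell\not\ni p}H^0(\ell^\circ,L_t).
\]
Each of these lines meets the lines through $p$ at distinct points. Thus $L_t$ is nontrivial on each~$\ell^\circ$, and the last term vanishes.
\end{proof}

\begin{thebibliography}{MFK}

\bibitem[Ar]{Ar} D.~Arapura, \emph{Geometry of cohomology support loci for local systems. I}, J. Algebraic Geom. \textbf{6} (1997), 563--597.

\bibitem[Art]{Art} E.~Artal Bartolo, \emph{Topology of arrangements and position of singularities}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{23} (2014), 223--265.

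\bibitem[ACM]{ACM} E.~Artal Bartolo, J.~I.~Cogolludo-Agust\'{\i}n, and D.~Matei, \emph{Characteristic varieties of quasi-projective manifolds and orbifolds}, Geom. Topol. \textbf{17} (2013), 273--309.

\bibitem[BPV]{BPV} W.~Barth, C.~Peters, and A.~Van de Ven, \emph{Compact complex surfaces}, Springer, 1984.

\bibitem[dBP]{dBP} M.~de Borbon and D.~Panov, \emph{The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, preprint.

\bibitem[BW]{BW} N.~Budur and B.~Wang, \emph{Cohomology jump loci of quasi-projective varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{48} (2015), 227--236.

\bibitem[CL]{CL} J.~I.~Cogolludo-Agust\'{\i}n and A.~Libgober, \emph{Mordell--Weil groups of elliptic threefolds and the Alexander module of plane curves}, J. Reine Angew. Math. \textbf{697} (2014), 15--55.

\bibitem[CDO]{CDO} D.~Cohen, A.~Dimca, and P.~Orlik, \emph{Nonresonance conditions for arrangements}, Ann. Inst. Fourier \textbf{53} (2003), 1883--1896.

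\bibitem[CS]{CS} D.~Cohen and A.~Suciu, \emph{On Milnor fibrations of arrangements}, J. London Math. Soc. (2) \textbf{51} (1995), 105--119.

\bibitem[DSW]{DSW} Z.~Dvir, S.~Saraf, and A.~Wigderson, \emph{Improved rank bounds for design matrices and a new proof of Kelly's theorem}, Forum Math. Sigma \textbf{2} (2014), e4.

\bibitem[Es]{Es} H.~Esnault, \emph{Fibre de Milnor d'un c\^one sur une courbe plane singuli\`ere}, Invent. Math. \textbf{68} (1982), 477--496.

\bibitem[FY]{FY} M.~Falk and S.~Yuzvinsky, \emph{Multinets, resonance varieties, and pencils of plane curves}, Compos. Math. \textbf{143} (2007), 1069--1088.

\bibitem[KN]{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math., vol.~732, Springer, 1979, 233--243.

\bibitem[La]{La} A.~Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. (3) \textbf{86} (2003), 358--396.

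\bibitem[Li]{Li} A.~Libgober, \emph{Eigenvalues for the monodromy of the Milnor fibers of arrangements}, Trends in singularities, Birkh\"auser, 2002, 141--150.

\bibitem[LY]{LY} A.~Libgober and S.~Yuzvinsky, \emph{Cohomology of the Orlik--Solomon algebras and local systems}, Compos. Math. \textbf{121} (2000), 337--361.

\bibitem[MFK]{MFK} D.~Mumford, J.~Fogarty, and F.~Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

\bibitem[NR]{NR} T.~Napier and M.~Ramachandran, \emph{$L^2$ Castelnuovo--de Franchis, the cup product lemma, and filtered ends of K\"ahler manifolds}, J. Topol. Anal. \textbf{1} (2009), 29--64.

\bibitem[PS]{PS} S.~Papadima and A.~Suciu, \emph{The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy}, Proc. London Math. Soc. (3) \textbf{114} (2017), 961--1004.

\bibitem[PY]{PY} J.~V.~Pereira and S.~Yuzvinsky, \emph{Completely reducible hypersurfaces in a pencil}, Adv. Math. \textbf{219} (2008), 672--688.

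\bibitem[Su]{Su} A.~Suciu, \emph{Translated tori in the characteristic varieties of complex hyperplane arrangements}, Topology Appl. \textbf{118} (2002), 209--223.

\bibitem[Yu]{Yu} S.~Yuzvinsky, \emph{A new bound on the number of special fibers in a pencil of curves}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1641--1648.

\end{thebibliography}

\end{document}
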